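\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\Z}{\mathbb Z}

\title{Spherical twists and autoequivalence groups of algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a complex on a smooth projective surface that is supported on curves, is invariant under the canonical bundle, and has only scalar self-maps in degrees $\le 0$.
We show that spherical twists along $(-2)$-curves carry it to a shift of a sheaf, with no restriction on the configuration of the curves.
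For every surface whose canonical class is not numerically trivial, we deduce (1) a classification of the spherical objects, and (2) the description of the autoequivalence group conjectured by Uehara.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface with canonical class $K$ and bounded derived category $D(X)$.
What are the symmetries of $D(X)$?
Shifts, line bundles and automorphisms of $X$ always act, and there is nothing else when $K$ or $-K$ is ample \cite{BO}.
A $(-2)$-curve $C$ contributes the spherical twists in the sheaves $\cO_C(a)$ \cite{ST}; let $B(X)$ be the group generated by all of these.
A relatively minimal elliptic fibration contributes relative Fourier--Mukai transforms \cite{Br1}.
Uehara conjectured that this list is complete whenever $K$ is not numerically trivial \cite{Ue1,Ue2}.
We prove his conjecture.

The main task is to simplify a complex supported on curves.
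We call $E\in D(X)$ a \emph{brick} if its support has dimension at most one and
\[
E\otimes\omega_X\cong E,\qquad \Hom^{<0}(E,E)=0,\qquad \Hom^0(E,E)=\mathbb C.
\]
Our starting point is the phase reduction procedure of Bapat, Deopurkar and Licata \cite{BDL}.
They twist an object in a stable factor at one end of its Harder--Narasimhan filtration, and use the absence of negative self-extensions to see that the other end does not get worse.
Their procedure terminates when the set of phases is discrete.
On a surface this already fails for a single $(-2)$-curve, and the curves may also form an affine or indefinite configuration.

We first adapt the procedure to perverse coherent sheaves (Section~\ref{sec:ends}).
We then replace discreteness of phases by a different measure of progress, namely the nef part of the Zariski decomposition of $c_1$ of the last cohomology sheaf (Section~\ref{sec:bricks}).
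This gives the following result, proved as Theorem~\ref{thm:brick}.

\begin{theorem}\label{intro:brick}
On any smooth complex projective surface, every brick can be carried to a shift of a sheaf by spherical twists along the $(-2)$-curves in its support.
\end{theorem}

Section~\ref{sec:applications} contains three applications.
The first is Corollary~\ref{cor:spherical}.

\begin{theorem}\label{intro:spherical}
If $K$ is not numerically trivial, then every spherical object of $D(X)$ has the form $g(\cO_C(a))[m]$, where $C$ is a $(-2)$-curve and $g\in B(X)$.
\end{theorem}

Ishii and Uehara \cite{IU} proved this for objects supported on a chain of $(-2)$-curves.
For an ADE configuration, the classifications in \cite{BDL,HW} concern the smaller category generated by the sheaves $\cO_C(-1)$, which contains no skyscraper sheaves; see also \cite{Ch}.
Shimpi \cite{Sh} classifies the bricks in the heart of perverse sheaves of a flopping contraction.

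The second application, Corollary~\ref{cor:factor}, holds for all surfaces, including K3 and Enriques surfaces.
Call an equivalence \emph{standard} if it has the form $L\otimes f_*(-)[m]$ for an isomorphism $f$ and a line bundle $L$.

\begin{theorem}\label{intro:factor}
Let $\Phi\colon D(X')\to D(X)$ be an equivalence between smooth complex projective surfaces that takes at least one skyscraper sheaf to a shift of a skyscraper sheaf.
Then $\Phi$ is a standard equivalence followed by an element of $B(X)$.
\end{theorem}

The third application, Corollary~\ref{cor:auteq}, is Uehara's conjecture.

\begin{theorem}\label{intro:auteq}
Suppose that $K$ is not numerically trivial.
\begin{enumerate}
\item If $X$ has no relatively minimal elliptic fibration, then
\[
\Aut D(X)=\bigl(\langle B(X),\Pic X\rangle\rtimes\Aut X\bigr)\times\Z[1].
\]
\item Suppose that $X$ has a relatively minimal elliptic fibration, with general fibre $F$.
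Then every autoequivalence is a composite $g\circ\Psi\circ\Phi_0$, where $\Phi_0$ is standard, $\Psi$ is the identity or one of Bridgeland's relative Fourier--Mukai transforms, and $g\in B(X)$.
The autoequivalences that fix the numerical classes of $\cO_x$ and $\cO_F$ form the group
\[
\bigl(\langle B(X),\ L\in\Pic X \text{ with } L\cdot F=0\rangle\rtimes\Aut X\bigr)\times\Z[2].
\]
\end{enumerate}
\end{theorem}

In case (2), Uehara \cite{Ue1} showed that $\Aut D(X)$ acts on the lattice spanned by these two classes through an explicit subgroup of $\mathrm{SL}_2(\Z)$.
The displayed group is the kernel that he conjectured.
He proved this when all reducible fibres are non-multiple of type $I_n$.
Case (1) was known when the $(-2)$-curves form disjoint chains \cite{IU,BP,Ue2}.
To our knowledge, the conjecture was open in general already for surfaces of general type whose canonical model has a $D$ or $E$ singularity, and for elliptic surfaces with a reducible additive fibre.

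Besides \cite{BDL}, two earlier ideas enter the proof.
Lemma~\ref{lem:ext} is the spectral sequence argument that Ishii and Uehara used for spherical objects.
The nef part of a Zariski decomposition plays the role of the harmonic extension in OpenAI's proof of the $K(\pi,1)$ conjecture for Artin groups \cite{OAI}, and our treatment of successive cohomology objects is akin to the isolated-layer argument there.
We use no result of that paper.

We do not determine the relations in $B(X)$, nor the full autoequivalence group of a K3 or Enriques surface.

\section{Background on spherical twists and perverse sheaves}\label{sec:background}

Until Section~\ref{sec:applications}, all objects under discussion have support of dimension at most one.
For two such objects, Riemann--Roch reads
\begin{equation}\label{eq:rr}
\chi(A,B)=-c_1(A)\cdot c_1(B).
\end{equation}
Call $A$ \emph{invariant} if $A\otimes\omega_X\cong A$.
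If one of $A$ and $B$ is invariant, then Serre duality gives $\Hom^i(A,B)\cong\Hom^{2-i}(B,A)^\vee$.
In this situation we say that $A$ and $B$ are \emph{orthogonal} if all these spaces vanish.

Let $C$ be an irreducible curve in the support of an invariant object.
Pulling back a suitable cohomology sheaf to the normalisation of $C$ and discarding torsion gives a non-zero vector bundle that is unchanged by tensoring with $\omega_X$.
Hence $K\cdot C=0$.
If also $C^2<0$, then $C$ is a $(-2)$-curve.

An invariant object $S$ is \emph{spherical} if $\Hom^*(S,S)\cong H^*(S^2,\mathbb C)$.
Its twist $\sigma_S$ and the inverse twist fit into triangles
\[
\Hom^*(S,E)\otimes S\to E\to\sigma_SE,\qquad
\sigma_S^{-1}E\to E\to\Hom^*(E,S)^\vee\otimes S.
\]
We have $\sigma_SS=S[-1]$, and $\sigma_{\Phi S}=\Phi\sigma_S\Phi^{-1}$ for every equivalence $\Phi$.
The twist fixes objects orthogonal to $S$, changes nothing away from the support of $S$, and takes bricks to bricks.
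It acts on numerical classes by the reflection $v\mapsto v-\chi(S,v)[S]$.
For $S=\cO_C(a)$, the induced reflection of divisor classes is $s_C(D)=D+(D\cdot C)C$.

For a closed subset $Z\subset X$, let $B_Z$ be the group generated by the twists in the sheaves $\cO_C(a)$, where $a\in\Z$ and $C\subset Z$ is a $(-2)$-curve.
It is normalised by $\Pic X$.

\begin{lemma}\label{lem:ext}
Let $E$ be a brick, and let $V^i$ be its cohomology objects for a bounded $t$-structure preserved by $\otimes\,\omega_X$.
Then the $V^i$ are invariant, and $\Hom^1(V^i,V^j)=0$ for $i\ne j$.
\end{lemma}

\begin{proof}
Invariance is clear.
By duality, the spectral sequence
\[
E_2^{p,q}=\bigoplus_i\Hom^p(V^i,V^{i+q})\ \Longrightarrow\ \Hom^{p+q}(E,E)
\]
is concentrated in $0\le p\le2$.
So $E_2^{1,q}$ is a subquotient of $\Hom^{q+1}(E,E)$, and vanishes for $q\le-2$.
The identity spans $\Hom^0(E,E)$ and has non-zero image in $E_2^{0,0}$, so $E_2^{1,-1}=0$ too.
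Duality gives the cases $q\geq1$.
\end{proof}

\begin{lemma}\label{lem:sheaf}
A spherical sheaf $E$ whose support $Z$ has dimension at most one lies in the $B_Z$-orbit of some $\cO_C(a)$, with $C\subset Z$ a $(-2)$-curve.
In particular, $\sigma_E\in B_Z$.
\end{lemma}

\begin{proof}
We induct on the degree of $c_1(E)$ with respect to an ample divisor.
Since $c_1(E)^2=-2$, there is a curve $C\subset Z$ with $C\cdot c_1(E)<0$, and it is a $(-2)$-curve.
The sheaf $E$ is pure, since a subsheaf $\cO_x$ would give a non-scalar endomorphism $E\to\cO_x\to E$.
By \eqref{eq:rr}, for each $a$ one of $\Hom(\cO_C(a),E)$ and $\Hom(E,\cO_C(a))$ is non-zero.
The first vanishes for $a\gg0$ and the second for $a\ll0$.
So there is a largest $a$ such that $S=\cO_C(a)$ has a non-zero map to $E$.

Such a map is injective.
Hence either $E\cong S$, and we are done, or $\Hom(E,S)=0$.
The image of the evaluation map $\Hom(S,E)\otimes S\to E$ is a vector bundle on $C$ whose summands have degree at least $a$, and therefore exactly $a$.
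It follows that the evaluation map is injective.
Thus $\sigma_SE$ is a sheaf, and its first Chern class $s_C(c_1(E))$ has smaller degree.
\end{proof}

Let $J\subset X$ be a union of $(-2)$-curves with negative definite intersection matrix, possibly empty.
Let $\pi\colon X\to Y$ be its contraction to rational double points \cite{Ar}, and put $S_C=\cO_C(-1)$ for each curve $C\subset J$.
Let $\cP$ be the category of complexes $M$ with cohomology sheaves only in degrees $-1$ and $0$ such that
\[
R^1\pi_*H^0(M)=0,\qquad \pi_*H^{-1}(M)=0,\qquad \Hom(S_C,H^{-1}(M))=0\ \text{ for all }C\subset J.
\]
This is the category ${}^0\mathrm{Per}(X/Y)$.
We use the following standard facts \cite{Br2,VdB,KV}.

\begin{itemize}
\item The category $\cP$ is the noetherian heart of a bounded $t$-structure, which is local over $Y$ and is preserved by $\otimes\,\omega_X$.
Each $M\in\cP$ sits in an exact sequence $0\to H^{-1}(M)[1]\to M\to H^0(M)\to0$ in $\cP$.
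The sheaf $H^{-1}(M)$ is supported on $J$ and has no zero-dimensional subsheaf.
\item Let $J_0$ be a connected component of $J$, with fundamental cycle $F_0$.
The objects of $\cP$ supported on $J_0$ have finite length.
The simple ones are the $S_C$ for $C\subset J_0$, together with $\omega_{F_0}[1]$.
They are spherical, and under $\chi$ their classes are the simple roots of an affine root system whose null root $\delta$ is the class of a point.
\end{itemize}

Write $\Sigma(J_0)$ for this set of simple objects, and $\Sigma(J)$ for the union over all components.
By Lemma~\ref{lem:sheaf}, their twists lie in $B_J$.
For $\Sigma\subset\Sigma(J)$, let $\langle\Sigma\rangle\subset\cP$ be the Serre subcategory generated by $\Sigma$.
We write $\pH^i$ for cohomology with respect to $\cP$, reserving $H^i$ for cohomology sheaves.
The symbols $\cP^{[a,b]}$, $\cP^{\le b}$, $\cP^{\ge a}$ and the truncations $\tau$ refer to this $t$-structure.
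Subobjects and quotients are taken in $\cP$ unless we say otherwise.

For $S\in\Sigma(J)$ and $V\in\cP$, the defining triangles give
\begin{equation}\label{eq:twist}
\begin{aligned}
\sigma_SV&\in\cP^{[0,1]},& \pH^1(\sigma_SV)&=\Hom(V,S)^\vee\otimes S,\\
\sigma_S^{-1}V&\in\cP^{[-1,0]},& \pH^{-1}(\sigma_S^{-1}V)&=\Hom(S,V)\otimes S.
\end{aligned}
\end{equation}
Consequently, let $E\in\cP^{[k,0]}$.
If $S$ is not a quotient of $\pH^0E$, then $\sigma_SE\in\cP^{[k,0]}$ and $\pH^k(\sigma_SE)=\pH^0(\sigma_S\,\pH^kE)$.
If $S$ is not a subobject of $\pH^kE$, then $\sigma_S^{-1}E\in\cP^{[k,0]}$ and $\pH^0(\sigma_S^{-1}E)=\pH^0(\sigma_S^{-1}\,\pH^0E)$.

\section{Improving the ends of a complex using spherical twists}\label{sec:ends}

Fix $J$ and $\cP$ as above.
In this section we remove simple objects from one end of a brick without lengthening it at the other end.
We begin by tracking subobjects and quotients through a twist.
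Part (3) of the next lemma is a form of the enveloping lemma in \cite[\S4]{BDL}.

\begin{lemma}\label{lem:subs}
Let $S\in\Sigma\subset\Sigma(J)$, let $s$ be the reflection in $[S]$, and let $V\in\cP$.
\begin{enumerate}
\item For each subobject $A$ of $\pH^0(\sigma_SV)$, there are a subobject $A'$ of $V$ and $r\ge0$ with $[A]=s[A']-r[S]$.
\item For each quotient $A$ of $\pH^0(\sigma_S^{-1}V)$, there are a quotient $A'$ of $V$ and $r\ge0$ with $[A]=s[A']-r[S]$.
\item Suppose that $V=\pH^kE$ for some $E\in\cP^{\ge k}$, and that $\Hom(S,V)=0$.
For each subobject $A$ of $\pH^k(\sigma_S^{-1}E)$, there are a subobject $A'$ of $V$ and $r\ge0$ with $[A]=s[A']+r[S]$.
\end{enumerate}
In each case $A$ and $A'$ are the same subobject or quotient away from the support of $S$, and $A\in\langle\Sigma\rangle$ if and only if $A'\in\langle\Sigma\rangle$.
\end{lemma}

\begin{proof}
For (1), note that $\Hom(S,\pH^0(\sigma_SV))=\Hom(S[1],V)=0$.
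So $\Hom(S,A)=0$, and $\sigma_S^{-1}A\in\cP$.
The cone of $A\to\sigma_SV$ lies in $\cP^{\ge0}$.
By \eqref{eq:twist}, the kernel of the corresponding map $\sigma_S^{-1}A\to V$ is therefore $S^{\oplus r}$ for some $r$.
Let $A'$ be the image of this map.
Part (2) is dual.

For (3), the object $\pH^k(\sigma_S^{-1}E)$ contains $\sigma_S^{-1}V$, and the quotient is a sum of copies of $S$.
Let $A_0$ be the kernel of $A\to\Hom(A,S)^\vee\otimes S$.
Then $A_0\subset\sigma_S^{-1}V$, and $\Hom(A_0,S)=0$ because $\Ext^1(S,S)=0$.
Hence $A'=\sigma_SA_0$ lies in $\cP$.
The map $A'\to V$ is injective, since its cone $\sigma_S(\sigma_S^{-1}V/A_0)$ lies in $\cP^{\ge0}$.

The last assertion holds because each construction only adds or removes copies of $S$.
\end{proof}

The next lemma is what protects the opposite end.
Its proof follows \cite[\S3]{BDL}.

\begin{lemma}\label{lem:ends}
Let $E\in\cP^{\le0}$ be a brick and let $k<0$.
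Let $Q$ be a quotient of $\pH^0E$ that is orthogonal to $\pH^iE$ for all $i<k$.
Then $\Hom(Q,\pH^kE)=0$.
\end{lemma}

\begin{proof}
A map $f\colon Q\to\pH^kE$ gives a map $Q[-k]\to\tau_{\ge k}E$, which lifts to $E$ by orthogonality.
The composite $E\to Q\to E[k]$ vanishes because $k<0$.
On $\pH^0$ it induces the surjection $\pH^0E\to Q$ followed by $f$.
So $f=0$.
\end{proof}

\begin{lemma}\label{lem:points}
Let $J_0$ be a connected component of $J$, let $x\in J_0$, and let $V\in\cP$.
\begin{enumerate}
\item If $x$ lies in the support of $H^0(V)$ and no $S_C$ with $C\subset J_0$ is a quotient of $V$, then $\cO_x$ is a quotient of $V$.
\item If $x$ lies in the support of $H^{-1}(V)$, then $\Hom(\cO_x,H^{-1}(V)[1])\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaves $S_C$ have Euler characteristic $0$, while $\omega_{F_0}[1]$ and $\cO_x$ have Euler characteristic $1$.
So $\omega_{F_0}[1]$ occurs exactly once as a composition factor of $\cO_x$.
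Let $I$ be the image of a non-zero map $V\to\cO_x$.
A simple quotient of $I$ is a quotient of $V$, so it is $\omega_{F_0}[1]$.
Thus $\cO_x/I$ is an iterated extension of the $S_C$.
As $\Hom(\cO_x,S_C)=0$, we get $I=\cO_x$, proving (1).

For (2), put $G=H^{-1}(V)$.
We have $\Hom(\cO_x,G)=0$, $\Ext^2(\cO_x,G)=\Hom(G,\cO_x)^\vee\neq0$ and $\chi(\cO_x,G)=0$.
Hence $\Ext^1(\cO_x,G)\ne0$.
\end{proof}

\begin{proposition}\label{prop:clear}
Let $E\in\cP^{\le0}$ be a brick, let $k<0$, and let $J_0$ be a connected component of $J$.
Let $\Sigma\subset\Sigma(J_0)$ consist of objects orthogonal to $\pH^iE$ for all $i<k$.
By twists and inverse twists in objects of $\Sigma$, keeping $E$ in $\cP^{\le0}$ and leaving $\tau_{<k}E$ unchanged, we can achieve either of the following.
\begin{enumerate}
\item No object of $\Sigma$ is a subobject of $\pH^kE$. Here we assume that $\Sigma\ne\Sigma(J_0)$, or that $\Hom(\cO_x,\pH^kE)=0$ for all $x\in J_0$.
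\item No object of $\Sigma$ is a quotient of $\pH^0E$. Here we assume that $\Sigma\ne\Sigma(J_0)$.
\end{enumerate}
If $E\in\cP$ and $E$ is not in the $B_J$-orbit of an object of $\Sigma$, then (2) can be achieved while keeping $E$ in $\cP$.
\end{proposition}

\begin{proof}
For (1), suppose that $S\in\Sigma$ is a subobject of $V=\pH^kE$.
By Lemma~\ref{lem:ends}, it is not a quotient of $\pH^0E$.
The twist $\sigma_S$ therefore keeps $\tau_{\ge k}E$ in $\cP^{[k,0]}$, and it fixes $\tau_{<k}E$.
Replace $E$ by $\sigma_SE$, which replaces $V$ by $\pH^0(\sigma_SV)$.
We must show that this step cannot be repeated indefinitely.

We claim that there is a linear functional $\lambda$ on the root lattice of $\Sigma$ such that
\begin{enumerate}
\item[(a)] $\lambda[A]>0$ for every non-zero subobject $A\subset V$ in $\langle\Sigma\rangle$, and
\item[(b)] $\lambda$ is positive on only finitely many positive real roots.
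\end{enumerate}
If $\Sigma\ne\Sigma(J_0)$, then the root system is finite, and we take $\lambda$ to be the length.
Otherwise $\Hom(\cO_x,V)=0$ for all $x\in J_0$.
By Lemma~\ref{lem:points}(2), every $A$ as in (a) is then a sheaf, and it is pure of dimension one.
These $A$ lie in a single subobject of finite length, so they have finitely many classes.
Let $L$ be ample, and put $\lambda[A]=L\cdot c_1(A)-\epsilon\chi(A)$ for a small $\epsilon>0$.
Then (a) holds, and (b) holds because $\lambda(\delta)<0$.

At each step we have $\lambda[S]>0$ by (a).
Replace $\lambda$ by $\lambda\circ s$.
This lowers the number of roots counted in (b) by one.
It also preserves (a), since Lemma~\ref{lem:subs}(1) gives $\lambda(s[A])=\lambda[A']+r\lambda[S]$.
So the process stops.

For (2), apply $\sigma_S^{-1}$ whenever $S\in\Sigma$ is a quotient of $\pH^0E$.
By Lemma~\ref{lem:ends}, $S$ is not a subobject of $\pH^kE$, so $\tau_{\ge k}E$ stays in $\cP^{[k,0]}$.
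The process stops by the same argument, with quotients in place of subobjects and Lemma~\ref{lem:subs}(2) in place of Lemma~\ref{lem:subs}(1).
For the last statement, observe that a brick in $\cP$ that has $S$ both as a quotient and as a subobject is isomorphic to $S$.
\end{proof}

The final result of this section compares the quotients of $\pH^0E$ with the last cohomology sheaves of twists of $E$.
Let $W_J$ be the finite group generated by the reflections $s_C$ for $C\subset J$.

\begin{proposition}\label{prop:nef}
Let $n\geq 1$ and $E\in\cP^{[-n,0]}$, and suppose that $\pH^{-n}E$ has no non-zero subobject supported on $J$.
Put $M=\pH^0E$, and let $D$ be a divisor class.
Then there exist $g\in B_J$, $w\in W_J$ and a subobject $T\subset M$ supported on $J$ such that
\begin{enumerate}
\item the cohomology sheaves of $gE$ lie in degrees $[-n,0]$,
\item $wD\cdot C\ge0$ for all curves $C\subset J$, and
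\item $D\cdot c_1(M/T)\ge wD\cdot c_1(H^0(gE))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D_0=D$ and $E_0=E$.
If $D_t\cdot C<0$ for some $C\subset J$, choose such a curve and put $D_{t+1}=s_CD_t$ and $E_{t+1}=\sigma_{S_C}^{-1}E_t$.
Each step lowers the number of positive roots of $J$ that meet $D_t$ negatively.
So we arrive at $D_u=wD$ and $E_u=gE$ satisfying (2).

Let $\Sigma'$ be the set of all the $S_C$.
We show by induction that $E_t\in\cP^{[-n,0]}$, and that every non-zero subobject $A\subset\pH^{-n}E_t$ supported on $J$ lies in $\langle\Sigma'\rangle$ and satisfies $D_t\cdot c_1(A)>0$.
For $t=0$ there is no such $A$.
If the claim holds for $t$, then the chosen $S_C$ is not a subobject of $\pH^{-n}E_t$, so $E_{t+1}\in\cP^{[-n,0]}$.
For a non-zero $A\subset\pH^{-n}E_{t+1}$ supported on $J$, Lemma~\ref{lem:subs}(3) gives $A\in\langle\Sigma'\rangle$ and
\[
D_{t+1}\cdot c_1(A)=D_t\cdot c_1(A')-r\,D_t\cdot C>0 .
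\]
This proves the claim.
The objects of $\langle\Sigma'\rangle$ are sheaves, so the subobject $H^{-1}(\pH^{-n}E_u)[1]$ of $\pH^{-n}E_u$ is zero.
This gives (1).

The sheaf $A_u=H^0(E_u)$ is a quotient of $\pH^0E_u$ whose kernel is supported on $J$.
Applying Lemma~\ref{lem:subs}(2) repeatedly, we obtain quotients $A_t$ of $\pH^0E_t$, with kernels supported on $J$, such that
\[
D_{t+1}\cdot c_1(A_{t+1})=D_t\cdot c_1(A_t)+r\,D_t\cdot C\le D_t\cdot c_1(A_t).
\]
Taking $M/T=A_0$ gives (3).
\end{proof}

\section{Bricks are twists of sheaves}\label{sec:bricks}

\begin{theorem}[Theorem~\ref{intro:brick}]\label{thm:brick}
Let $E$ be a brick with support $Z$.
Then $gE$ is a shift of a sheaf for some $g\in B_Z$.
\end{theorem}

The proof occupies this section.
Assume that the theorem fails for $E$.
Let $n\ge1$ be the least integer such that some shift of an object of $B_Z\cdot E$ has its cohomology sheaves in degrees $[-n,0]$, and let $\Omega$ be the set of all such shifts.
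Each object of $\Omega$ is a brick with $H^0\ne0$.

For $E'\in\Omega$, regard $c_1(H^0(E'))$ as an effective divisor supported on $Z$, possibly zero.
It has a Zariski decomposition $P+N$ \cite{Za}.
That is, $P$ and $N$ are effective $\mathbb Q$-divisors, $P$ is nef, and the components of $N$ are orthogonal to $P$ and have negative definite intersection matrix.
Since $Z$ has finitely many components, the denominators of $P$ are bounded independently of $E'$.
Fix an ample divisor $L$.
Replace $E$ by an object of $\Omega$ that minimises $P\cdot L$ and, subject to this, minimises the number of components of $N$.
From now on $P$ and $N$ refer to this object, and $J$ is the support of $N$.
It is a negative definite union of $(-2)$-curves, so the results of Section~\ref{sec:ends} apply.

\begin{lemma}\label{lem:minimal}
If $g\in B_J$ and $gE\in\Omega$, then $c_1(H^0(gE))=P+N'$, where $N'$ is effective and its support is exactly $J$.
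\end{lemma}

\begin{proof}
Let $P'+N'$ be the Zariski decomposition of $c_1(H^0(gE))$.
Write $P'-P=R_+-R_-$, with $R_\pm$ effective and without common components.
The divisors $c_1(H^0(gE))$, $c_1(H^0(E))$ and $P$ agree away from $J$, so $R_+$ is supported on $J$.
Therefore
\[
0\le P'\cdot R_+=(P'-P)\cdot R_+\le R_+^2,
\]
which forces $R_+=0$.
The minimality of $P\cdot L$ now gives $P'=P$.
So $N'$ is supported on $J$, and it contains every curve of $J$ by the second minimality condition.
\end{proof}

Tensoring with a line bundle affects neither the problem nor the minimality conditions.
We may thus assume that $R^1\pi_*H^i(E)=0$ for all $i$, so that $\pH^iE=H^i(E)$.

For $E'\in B_J\cdot E$, let $\Sigma_k(E')$ be the set of objects of $\Sigma(J)$ that are orthogonal to $\pH^iE'$ for all $i<k$.
Say that $E'$ is \emph{clear below $k$} if $E'\in\cP^{[-n,0]}$ and, for every $i<k$, no object of $\Sigma_i(E')$ is a subobject of $\pH^iE'$.
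Suppose that this holds with $k>-n$.
Since $\Sigma_{-n}(E')=\Sigma(J)$, the object $\pH^{-n}E'$ then has no non-zero subobject supported on $J$.
In particular it is a sheaf, and hence $E'\in\Omega$.

\begin{lemma}\label{lem:exists}
Some object of $B_J\cdot E$ is clear below $0$.
\end{lemma}

\begin{proof}
For $x\in J$, the sheaf $\cO_x$ is a quotient sheaf of $H^0(E)$.
Since $\Hom(H^0(E),H^{-n}(E))=\Hom^{-n}(E,E)=0$, we have $\Hom(\cO_x,H^{-n}(E))=0$.
So Proposition~\ref{prop:clear}(1) applies with $k=-n$ and $\Sigma=\Sigma(J_0)$, for each component $J_0$ in turn.
Twists along one component change nothing near the others.
We obtain an object that is clear below $-n+1$.

Now let $E'$ be clear below $k$, where $-n<k<0$.
We treat one component $J_0$ at a time, using only twists in $\Sigma=\Sigma_k(E')\cap\Sigma(J_0)$ as provided by Proposition~\ref{prop:clear}.
These leave $\tau_{<k}E'$ unchanged, so $E'$ remains clear below $k$ and $\Sigma_k(E')$ does not change.
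It suffices to arrange that no object of $\Sigma$ is a subobject of $\pH^kE'$.

If $\Sigma\ne\Sigma(J_0)$, this is Proposition~\ref{prop:clear}(1).
If $\Sigma=\Sigma(J_0)$, first use Proposition~\ref{prop:clear}(2) to arrange that no $S_C$ with $C\subset J_0$ is a quotient of $\pH^0E'$.
By Lemma~\ref{lem:minimal}, the support of $H^0(E')$ contains $J_0$.
By Lemma~\ref{lem:points}(1), each $\cO_x$ with $x\in J_0$ is then a quotient of $\pH^0E'$.
It lies in $\langle\Sigma\rangle$, so Lemma~\ref{lem:ends} gives $\Hom(\cO_x,\pH^kE')=0$.
Now Proposition~\ref{prop:clear}(1) applies again.
\end{proof}

\begin{lemma}\label{lem:single}
If $E'\in B_J\cdot E$ is clear below $0$, then $E'\in\cP$.
\end{lemma}

\begin{proof}
Put $M=\pH^0E'$ and $\Sigma_i=\Sigma_i(E')$.
Since $E'\in\Omega$, we have $M\ne0$.
Let $T_{\max}$ be the largest subobject of $M$ supported on $J$; it lies in $\langle\Sigma_{-n}\rangle$.
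Let $-n\le i<0$, and assume that $T_{\max}\in\langle\Sigma_i\rangle$.
We show that $V=\pH^iE'$ is orthogonal to $M$, and that $T_{\max}\in\langle\Sigma_{i+1}\rangle$.

Let $T\subset T_{\max}$ be any subobject.
We have $\Hom(T,V)=0$ because $E'$ is clear below $0$, and $\Hom^1(M,V)=0$ by Lemma~\ref{lem:ext}.
Hence $\Hom^1(M/T,V)=0$.
Putting $D=c_1(V)$, we get from \eqref{eq:rr} that
\begin{equation}\label{eq:negative}
D\cdot c_1(M/T)=-\dim\Hom^0(M/T,V)-\dim\Hom^2(M/T,V)\le0 .
\end{equation}
On the other hand, Proposition~\ref{prop:nef} and Lemma~\ref{lem:minimal} provide a particular $T$ for which
\[
D\cdot c_1(M/T)\ \ge\ wD\cdot(P+N')\ =\ D\cdot P+wD\cdot N'.
\]
Here $D\cdot P\ge0$, because $D$ is effective away from $J$, while $P$ is nef and orthogonal to the curves of $J$.
Also $wD$ meets every curve of $J$ non-negatively, and $N'$ contains every such curve.
Comparing with \eqref{eq:negative}, we conclude that $D\cdot P=0$ and that $wD$ is orthogonal to all curves of $J$.
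So $wD$ is fixed by $W_J$, and $D=wD$.

For every $T\subset T_{\max}$, the class $c_1(M/T)$ differs from $P$ by a divisor supported on $J$.
Thus equality holds in \eqref{eq:negative} for every $T$, and $V$ is orthogonal to every $M/T$.
Taking $T=0$ shows that $V$ is orthogonal to $M$.
Letting $T$ run through a composition series of $T_{\max}$ shows that $V$ is orthogonal to all its composition factors.
That is, $T_{\max}\in\langle\Sigma_{i+1}\rangle$.

By induction, $M$ is orthogonal to $\tau_{<0}E'$, so $E'\cong M\oplus\tau_{<0}E'$.
A brick is indecomposable, and hence $E'\cong M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brick}]
By Lemmas~\ref{lem:exists} and~\ref{lem:single}, the orbit $B_J\cdot E$ contains an object $M\in\cP$.
No object of this orbit is a shift of a sheaf.
By the last statement of Proposition~\ref{prop:clear}, we may therefore assume that no $S_C$ is a quotient of $M$.
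Both $H^{-1}(M)$ and $H^0(M)$ are non-zero.
Their supports meet, since $M$ is indecomposable; let $x\in J$ be a common point.
Lemma~\ref{lem:points} gives a non-zero composite
\[
M\twoheadrightarrow\cO_x\to H^{-1}(M)[1]\hookrightarrow M .
\]
It is not surjective, so it is not a scalar.
This contradicts the fact that $M$ is a brick.
\end{proof}

\section{Applications}\label{sec:applications}

We now allow objects with arbitrary support, and we make three preliminary observations.
First, if $K$ is not numerically trivial, then every invariant object has support of dimension at most one, since a cohomology sheaf of rank $r>0$ would give $rK\equiv0$.
Second, equivalences commute with Serre functors, so the image of a skyscraper sheaf is a brick as soon as its support has dimension at most one.
Third, suppose that a brick $E$ has numerically trivial $c_1$.
The twists preserve this property, so the sheaf provided by Theorem~\ref{thm:brick} is zero-dimensional.
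Having only scalar endomorphisms, it is a skyscraper sheaf.

\begin{corollary}[Theorem~\ref{intro:spherical}]\label{cor:spherical}
Every spherical object whose support has dimension at most one is of the form $g(\cO_C(a))[m]$, with $C$ a $(-2)$-curve and $g\in B(X)$.
If $K$ is not numerically trivial, this applies to all spherical objects, and $B(X)$ contains all spherical twists.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:brick} with Lemma~\ref{lem:sheaf} and the first observation.
\end{proof}

For the next result we use two standard facts about an equivalence $\Phi$ between smooth projective varieties \cite[Corollaries~6.14 and~5.23]{Hu}.
The set of points $x$ for which $\Phi(\cO_x)$ is a shifted skyscraper sheaf is open, and the shift is locally constant on it.
If this set is everything, then $\Phi$ is standard.

\begin{corollary}[Theorem~\ref{intro:factor}]\label{cor:factor}
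Let $\Phi\colon D(X')\to D(X)$ be an equivalence that takes some skyscraper sheaf to a shifted skyscraper sheaf.
Then $g\circ\Phi$ is standard for some $g\in B(X)$.
\end{corollary}

\begin{proof}
Let $U'\subset X'$ be the non-empty open set just described, and let $U\subset X$ be the corresponding set for $\Phi^{-1}$.
Suppose that there is a point $x\notin U'$, and put $E=\Phi(\cO_x)$.
Then $E$ is orthogonal to $\cO_y$ for all $y\in U$, so it is a brick supported on $Z=X\setminus U$.
All skyscraper sheaves on $X'$ have the same numerical class, so $c_1(E)\equiv0$.
By the third observation, $gE$ is a shifted skyscraper sheaf for some $g\in B_Z$.
Since $g$ fixes $\cO_y$ for $y\in U$, the open set attached to $g\circ\Phi$ contains both $U'$ and $x$.
We conclude by noetherian induction.
\end{proof}

The last application needs two published results.
Assume that $K$ is not numerically trivial.
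\begin{itemize}
\item If $X$ has no relatively minimal elliptic fibration, then for every autoequivalence $\Phi$ and general $x$, the support of $\Phi(\cO_x)$ is zero-dimensional. This is part of Uehara's trichotomy \cite{Ue2}.
\item Suppose that $X$ has a relatively minimal elliptic fibration with general fibre $F$, and let $\ell$ be the positive generator of $\{D\cdot F\mid D\in\Pic X\}$.
Let $a>0$ and $\gcd(a\ell,b)=1$.
By \cite{Br1}, there are a smooth projective surface $J_X(a,b)$ and an equivalence $\Psi\colon D(J_X(a,b))\to D(X)$ such that every stable bundle of rank $a$ and degree $b$ on a smooth fibre is the image of a skyscraper sheaf.
These are the relative Fourier--Mukai transforms.
\end{itemize}

\begin{corollary}\label{cor:auteq}
Theorem~\ref{intro:auteq} holds.
\end{corollary}

\begin{proof}
The groups $\Pic X$ and $\Aut X$ normalise $B(X)$.
Each element of $\langle B(X),\Pic X\rangle$ fixes the skyscraper sheaves of all points outside a curve.
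So this group, $\Aut X$ and the shift generate a product of the stated form.
Let $\Phi$ be an autoequivalence.

In case (1), choose $x$ such that $\Phi(\cO_x)$ has zero-dimensional support.
Then $\Phi(\cO_x)$ is a shifted skyscraper sheaf by the third observation, and Corollary~\ref{cor:factor} applies.

In case (2), the canonical bundle formula shows that $K$ is numerically a non-zero multiple of $F$.
So every curve orthogonal to $K$ lies in a fibre.
Each $\Phi(\cO_x)$ is a brick, and has connected support; hence it is supported on a single fibre.
These supports cover $X$, because no $\cO_y$ is orthogonal to all the $\Phi(\cO_x)$.
Choose $x$ such that $\Phi(\cO_x)$ is supported on a smooth fibre $F$.
There are no $(-2)$-curves in $F$, so Theorem~\ref{thm:brick} shows that $\Phi(\cO_x)$ is a shift of a sheaf $A$.
A local parameter on the base acts on $A$ by a nilpotent scalar, so $A$ is a sheaf on the elliptic curve $F$.
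As it has only scalar endomorphisms, it is a skyscraper sheaf or a stable vector bundle.

In the first case, Corollary~\ref{cor:factor} applies to $\Phi$.
In the second, let $a$ and $b$ be the rank and degree of $A$.
For $G=\Phi(\cO_X)$ we have
\[
\pm1=\chi(G,A)=b\operatorname{rk}(G)-a\,c_1(G)\cdot F,
\]
so $\gcd(a\ell,b)=1$.
With $\Psi$ as above, $\Psi^{-1}\Phi$ takes $\cO_x$ to a shifted skyscraper sheaf.
By Corollary~\ref{cor:factor}, we have $\Phi=\Psi\circ g'\circ\Phi_0$ with $\Phi_0$ standard and $g'\in B(J_X(a,b))$.
The conjugate $\Psi g'\Psi^{-1}$ is a product of spherical twists and their inverses on $X$, so it lies in $B(X)$ by Corollary~\ref{cor:spherical}.
This gives the factorisation in (2).

Finally, suppose that $\Phi$ fixes the numerical class of $\cO_x$.
By the third observation and Corollary~\ref{cor:factor}, we have $\Phi=g\circ(L\otimes f_*(-))[m]$, and $m$ is even.
Elements of $B(X)$ fix the classes of $\cO_x$ and $\cO_F$, because all $(-2)$-curves lie in fibres.
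Automorphisms fix them too, because they preserve $K$.
Tensoring with $L$ fixes $[\cO_x]$ and sends $[\cO_F]$ to $[\cO_F]+(L\cdot F)[\cO_x]$.
So $\Phi$ fixes both classes exactly when $L\cdot F=0$.
\end{proof}

\end{document}
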